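\documentclass{article}
\usepackage{amssymb}
\usepackage{amsmath}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title{A geometric characterization of $L$-functions by their zeros}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\textbf{Abstract:} Two different $L$-functions, automorphic or from the Selberg class, are shown to vanish to different orders at $\gg T\log T$ points up to height $T$, without any zero density or orthogonality hypothesis.

\section{Introduction}

By the explicit formula of prime number theory, the zeros of an $L$-function and the logarithms of prime powers form the support and the spectrum of one distribution. It is believed that two different primitive $L$-functions share no nontrivial zero, except possibly the central point. Far less has been proved, and the basic quantitative question is whether a positive proportion of the zeros must differ. An account of this subject can be found in Perelli \cite{Pe}. We say that $F$ is an $L$-\textit{function} if

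(i) $F(s)=\exp\sum b_F(n)n^{-s}$ for $\Re s>3/2$, where $n$ runs over the prime powers and $b_F(n)=O(n^{\theta})$ for some $\theta<1/2$;

(ii) the product of $F$ and some nonzero polynomial is entire of finite order;

(iii) there is a finite product $\gamma_F(s)=Q^s\prod\Gamma(\lambda_js+\kappa_j)$, with $Q>0$, $\lambda_j>0$ and $\Re\kappa_j>-\lambda_j/2$, such that $\Phi_F=\gamma_FF$ satisfies
\[
\Phi_F(s)=\omega\,\overline{\Phi_F(1-\bar s)},\qquad|\omega|=1.
\]
The number $d_F=2\sum\lambda_j$ is the degree, and $m_F(\rho)$ denotes the order of $\Phi_F$ at a point $\rho$. The \textit{Selberg class} $\mathcal S$ consists of the $L$-functions with $\Re\kappa_j\ge0$ that have no pole except possibly $s=1$, and whose Dirichlet coefficients obey the Ramanujan bound $a_F(n)=O(n^{\delta})$ for each $\delta>0$. Conditions (i)--(iii) also hold for the standard $L$-function of every unitary cuspidal automorphic representation of $GL_n$ over a number field, see \cite{RS}, \cite{LRS}. The general result on common zeros is due to M. R. Murty and V. K. Murty \cite{MM}.

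\begin{theorem}
\label{MM}If $F,G\in\mathcal S$ and $\sum_{|\Im\rho|\le T}|m_F(\rho)-m_G(\rho)|=o(T)$, then $F=G$.
\end{theorem}

For $F\ne G$ this sum is expected to have order $T\log T$, like the number of all zeros. This is the \textit{distinct zeros problem}, and its substantial case is $d_F=d_G$. Fujii \cite{Fu} treated Dirichlet $L$-functions. Bombieri and Perelli \cite{BP} obtained the order $T\log T$ under two assumptions: Selberg's orthogonality relations for the coefficients, and a zero density estimate near the critical line. Such an estimate is available for classical $L$-functions of degrees one and two. Unconditional results in arbitrary degree were given by Srinivas \cite{Sr}, who found a distinguishing zero in every interval of ordinates $[T,T+C\log\log T]$, and by Booker \cite{Bk}. As far as I know, the order $T$ has not been improved in general. We solve the problem in the following form.

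\begin{theorem}
\label{main}Let $F_1,\dots,F_k$ be $L$-functions and $\nu_1,\dots,\nu_k$ be complex numbers such that $b=\sum\nu_jb_{F_j}$ does not vanish identically. Set $m=\sum\nu_jm_{F_j}$ and
\[
N(T,U)=\#\{\rho:\ m(\rho)\ne0,\ T<\Im\rho\le T+U\}.
\]
Then, as $T\to\infty$ and uniformly for $\log T\le U\le T$,
\[
N(T,U)\ge\Big(\frac1{12\pi}-o(1)\Big)U\log U.
\]
\end{theorem}

\begin{corollary}
\label{cor}If $F\ne G$ are $L$-functions, then $m_F(\rho)\ne m_G(\rho)$ for at least $(\frac1{12\pi}-o(1))T\log T$ points with $0<\Im\rho\le T$. If moreover $d_F\le d_G$, then
\[
\sum_{0<\Im\rho\le T}\max\big(m_G(\rho)-m_F(\rho),0\big)\ge\Big(\frac1{24\pi}-o(1)\Big)T\log T.
\]
\end{corollary}

Thus for two different $L$-functions of the same degree $d$, a proportion at least $1/(12d)$ of the zeros of either one is not matched by zeros of the other. The points in Theorem \ref{main} are counted without multiplicity, so the case $G=1$ shows that every $L$-function $F\ne1$ has $\gg T\log T$ geometrically distinct zeros. The function $\zeta$ shows that the constant in Theorem \ref{main} cannot exceed $1/(2\pi)$; we do not determine its best value. The restriction $\theta<1/2$ is needed, since the zeros of $\zeta(s)$ and $(1+2^{1/2-s})\zeta(s)$ differ at only $O(T)$ points. The method also gives a strong multiplicity one theorem.

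\begin{theorem}
\label{smo}Let $F,G\in\mathcal S$, and let $0<\eta<1$ satisfy $\eta(d_F+d_G)<1$. Suppose that $a_F(p)-a_G(p)=u_p+v_p$ for all primes $p$, where
\[
\sum_p\frac{|u_p|\log p}{\sqrt p}<\infty,\qquad\sum_{p\le x}|v_p|^2=O(x^{\eta}).
\]
Then $F=G$.
\end{theorem}

In \cite{MM} the coefficients had to agree at $p$ and at $p^2$ for all but finitely many $p$. Kaczorowski and Perelli \cite{KP} removed the condition on squares for polynomial Euler products. Soundararajan \cite{So} allowed a thin set of exceptional primes, assuming a mean bound for $a_F(p^2)-a_G(p^2)$ that is slightly stronger than the axioms provide. Theorem \ref{smo} has no condition on squares, and the coefficients may differ at every prime.

Our proof shares the viewpoint of support and spectrum with the argument by which Palamodov \cite{Pa}, following Lev and Olevskii \cite{LO}, characterized Poisson type distributions. There a regularized autocorrelation replaces a distribution with arbitrary complex coefficients by a positive measure on its spectrum, and discreteness of the support is exploited through finite dimensionality. Both ideas have analogues here for the distribution of zeros. Its support bounds the rank of a certain operator from above. The positive measure is used to rescale this operator, after which two traces bound the rank from below. The rescaling is the reason why no information on the mean size of $b(p)$ is required.

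Some ingredients are borrowed. Our operators are sections of Weil's quadratic form, studied by Bombieri \cite{Bo}. I also recall recent work, for which I have no exact reference, where the rank and the first two traces of such sections are used to count simple zeros of $\zeta$ unconditionally. Rescaling a sparse matrix before estimating its rank by traces is the method of Barak, Dvir, Wigderson and Yehudayoff \cite{BDWY}. Equation (\ref{qve}) is the quadratic vector equation of random matrix theory \cite{AEK}, and the diagonal evaluation of prime sums is of the kind used in \cite{RS}.

\section{Preliminaries}

We may take the numbers $\nu_j$ real. Indeed, passing to their real or imaginary parts does not enlarge the support of $m$, and one of the two choices keeps $b\not\equiv0$. We may also suppose that
\begin{equation}
\log T\le U\le T/\log T,\label{range}
\end{equation}
because a longer interval splits into equal parts with lengths between $T/(2\log T)$ and $T/\log T$. From now on $(T,U)$ runs through an arbitrary sequence that satisfies (\ref{range}), with $T\to\infty$. Implied constants may depend on $F_j$, $\nu_j$ and all fixed parameters.

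For an $L$-function $F$, all zeros and poles of $\Phi_F$ lie in the strip $|\Re s-1/2|\le1$, and the poles are finite in number. The classical arguments (see \cite[Chapter 5]{IK}), which use only (i)--(iii), give
\begin{gather}
\sum_{|\Im\rho-t|\le1}|m_F(\rho)|\ll\log(2+|t|),\label{local}\\
\sum_{0<\Im\rho\le T}m_F(\rho)=\frac{d_F}{2\pi}T\log T+C_FT+O(\log T).\label{rvm}
\end{gather}
They also show that for large $|t|$ the interval $[t,t+1]$ contains an ordinate on which $\Phi_F'/\Phi_F=O(\log^2|t|)$ for $-1\le\Re s\le2$.

Write $\rho=1/2+iz_\rho$, so that $\Re z_\rho=\Im\rho$ and $|\Im z_\rho|\le1$. Put $d=\sum\nu_jd_{F_j}$ and
\[
g(t)=2\sum_j\nu_j\Re\frac{\gamma_{F_j}'}{\gamma_{F_j}}\Big(\frac12+it\Big).
\]
By Stirling's formula $g(t)\ll\log(2+|t|)$, and for a constant $g_0$,
\begin{equation}
g(t)=d\log t+g_0+O(1/t),\qquad t\to+\infty.\label{stir}
\end{equation}
The letter $r$ will run over the set formed by $1$ and all numbers $p^k$, where $p$ is prime and $k\in\mathbb Z\setminus\{0\}$. Set $H(r)=\max(r,1/r)$ and, for prime powers $n>1$,
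\[
c_n=-\frac{b(n)\log n}{\sqrt n},\qquad c_{1/n}=\overline{c_n},\qquad c_1=g(T).
\]
Only $c_1$ depends on $T$, and $c_1=O(U)$. Condition (i) implies
\begin{equation}
k^4|c_{p^k}|=O(1)\quad\text{uniformly in }p\text{ and }k\ne0.\label{ck}
\end{equation}

\begin{proposition}
\label{EF}If $h$ is entire and $h(z)=O(e^{-|z|})$ for $|\Im z|\le2$, then
\[
\sum_\rho m(\rho)h(z_\rho)=\frac1{2\pi}\int h(t)g(t)\,dt+\sum_{r\ne1}\frac{c_r}{2\pi}\int h(t)r^{-it}\,dt.
\]
\end{proposition}

\textit{Proof.} By real linearity it suffices to consider one function $F$. Integrate $h(-i(s-1/2))\Phi_F'(s)/\Phi_F(s)$ over the boundary of the strip $-1\le\Re s\le2$. The residues give the left side. On the line $\Re s=2$ we have
\[
\Phi_F'/\Phi_F=\gamma_F'/\gamma_F-\sum b_F(n)(\log n)n^{-s}.
\]
On the line $\Re s=-1$ we use $(\Phi_F'/\Phi_F)(s)=-\overline{(\Phi_F'/\Phi_F)(1-\bar s)}$. Each term can be moved to $\Re s=1/2$, since $\gamma_F$ has no zeros or poles in $\Re s\ge1/2$. This gives the right side. $\square$

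Next we choose the regularizing function. Fix $0<\varepsilon<1/4$ and set
\[
V=U^{1-\varepsilon},\qquad J=[T+U^{1-\varepsilon/2},\,T+U-U^{1-\varepsilon/2}],
\]
\[
w(z)=\frac1{V\sqrt\pi}\int_Je^{-(z-t)^2/V^2}dt.
\]
The function $w$ is entire, $0\le w\le1$ on $\mathbb R$, and $\int w^j\,dt\sim U$ for every fixed $j\ge1$. Moreover,
\begin{equation}
|w(z)|\ll\exp\big(-\dist(\Re z,J)^2/V^2\big),\qquad|\Im z|\le2.\label{wdec}
\end{equation}
The right side is at most $\exp(-U^{\varepsilon})$ when $\Re z\notin(T,T+U]$. We use the notation $\check\sigma(u)=\frac1{2\pi}\int\sigma(t)e^{itu}dt$ and put $W=\check w$. Then
\begin{equation}
|W(u)|\le\min(U,1/|u|)\,e^{-V^2u^2/4}.\label{W}
\end{equation}
Hence for any fixed $C\ge0$,
\begin{equation}
\int|W|e^{C|u|}du\ll\log U,\quad\int|uW|e^{C|u|}du\ll\frac1V,\quad\int|W|^2e^{C|u|}du\ll U.\label{Wint}
\end{equation}

Finally, let $\|K\|$ denote the Hilbert--Schmidt norm of an operator $K$, and let $s_1\ge s_2\ge\dots$ be its singular numbers. Schmidt's approximation theorem states that $\sum_{i>N}s_i^2\le\|K-K_0\|^2$ for every $K_0$ of rank at most $N$. Therefore
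\begin{equation}
\|K\|^2\le\sum_{i\le N}s_i^2+\|K-K_0\|^2.\label{schmidt}
\end{equation}

\section{Beginning of the proof}

Fix $A>0$ and set
\[
\ell=A\log U,\qquad I=[0,\ell],\qquad X=U^{A+\varepsilon},\qquad M=2(A+1)/\varepsilon.
\]
A measurable function $\varphi$ on $\mathbb R$, which may depend on $T$ and $U$, will be called a \textit{weight} if
\[
0\le\varphi(x)\le e^{-M\dist(x,I)}.
\]
In particular $\int\varphi\,dx\le\ell+1$. Given a weight and a function $\sigma\in L^1\cap L^\infty$, let $[\sigma]$ be the operator in $L^2(\mathbb R)$ with the kernel $\varphi(x)\check\sigma(x-y)\varphi(y)$. It is selfadjoint for real $\sigma$. By Plancherel's theorem, its singular numbers do not exceed $\sup|\sigma|$, and
\begin{equation}
\|[\sigma]\|^2\le\frac{\ell+1}{2\pi}\int|\sigma|^2dt.\label{HS}
\end{equation}
For $Y\ge1$ consider the real function
\[
\psi_Y(t)=\sum_{H(r)\le Y}c_rr^{-it}.
\]

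\begin{lemma}
\label{rank}Let $B(z)=\sum B_qq^{-iz}$, where $q$ runs over a fixed finite set of positive numbers and $B_q=O(1)$. For any weight, there is an operator $K_0$ of rank at most $N(T,U)$ such that
\[
\|[wB\psi_X]-K_0\|^2=o(U\ell).
\]
\end{lemma}

\textit{Proof.} Apply Proposition \ref{EF} to $h(z)=w(z)B(z)e^{iz(x-y)}$ and multiply by $\varphi(x)\varphi(y)$. We get an equality of kernels, which we write as
\begin{equation}
\sum_\rho m(\rho)w(z_\rho)B(z_\rho)E_\rho=[wB\psi_X]+[wB(g-c_1)]+\sum_{H(r)>X}c_r[wBr^{-it}].\label{id}
\end{equation}
Here $E_\rho$ is the operator with the kernel $\varphi(x)e^{iz_\rho x}\cdot\varphi(y)e^{-iz_\rho y}$. Its rank is at most one, whether $z_\rho$ is real or not. Let $K_0$ be the part of the left side with $T<\Im\rho\le T+U$. We estimate the three remainders; these estimates also show that both series converge in norm.

We have $\|E_\rho\|\le\int\varphi^2e^{2|x|}dx\ll U^{2A}$ and $B(z_\rho)=O(1)$. By (\ref{range}), (\ref{local}) and (\ref{wdec}), the norms of the other terms on the left have sum at most $U^{O(1)}\exp(-U^\varepsilon/2)=o(1)$.

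By (\ref{stir}), $g-c_1=O(U/T)=o(1)$ on $[T,T+U]$. Together with (\ref{wdec}) this gives $\int w^2|g-c_1|^2dt=o(U)$. Hence $\|[wB(g-c_1)]\|^2=o(U\ell)$ by (\ref{HS}).

For any $x$ and $\lambda$ we have $\dist(x,I)+\dist(x-\lambda,I)\ge|\lambda|-\ell$, whence
\[
\int\varphi(x)^2\varphi(x-\lambda)^2dx\le(\ell+1)e^{-M(|\lambda|-\ell)}.
\]
The kernel of $[wBr^{-it}]$ equals $\varphi(x)\varphi(y)\sum B_qW(x-y-\log qr)$. The last bound in (\ref{Wint}) therefore yields
\[
\|[wBr^{-it}]\|^2\ll U\ell\,\big(e^\ell/H(r)\big)^M.
\]
Since $c_r=O(1)$ for $r\ne1$, the last series in (\ref{id}) has norm
\[
\ll\sqrt{U\ell}\;X(e^\ell/X)^{M/2}=\sqrt{U\ell}\;U^{\varepsilon-1}.\qquad\square
\]

\section{Autocorrelation of distributions with spectrum at prime powers}

In this section we suppose that
\begin{equation}
\sum_{n>1}|c_n|^2=\infty,\label{div}
\end{equation}
and take $A=1/2-2\varepsilon$, so that $X=U^{1/2-\varepsilon}$. The Fourier transform of the autocorrelation of the regularized signal $w\psi_X$ is proportional to
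\[
\Big|\sum_{H(r)\le X}c_rW(u-\log r)\Big|^2.
\]
The peaks in this sum are well separated, and they define the even positive measure
\[
\mu=\sum_{H(r)\le X}|c_r|^2\delta_{\log r}.
\]
We know nothing about the way its mass is distributed. The next lemma compensates for this by a choice of the weight.

\begin{lemma}
\label{bal}There is a weight $\varphi>0$ such that the function $\alpha=\varphi^2$ satisfies
\begin{gather}
\alpha(x)\le e^{2M|x-y|}\alpha(y)\quad\text{for all }x,y,\label{lip}\\
\alpha\cdot(\mu*\alpha)\le1,\label{row}\\
S:=\int\alpha\cdot(\mu*\alpha)\,dx\ge(1-o(1))\ell,\qquad\int\varphi\,dx=o(\ell).\label{mass}
\end{gather}
\end{lemma}

\textit{Proof.} Put $\tau(x)=e^{2M\dist(x,I)}$. The functions $0\le\alpha\le1/\tau$ that obey (\ref{lip}) form a nonempty compact convex subset of $C_0(\mathbb R)$. Inequality (\ref{lip}) holds for $\tau$, and it is preserved by translations, by positive linear combinations and by taking the reciprocal of a positive function. Hence the continuous map $\alpha\mapsto1/(\tau+\mu*\alpha)$ sends this set to itself. By Schauder's theorem it has a fixed point:
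\begin{equation}
\alpha\cdot(\tau+\mu*\alpha)=1.\label{qve}
\end{equation}
Then $\varphi=\sqrt\alpha$ is a positive weight, and (\ref{lip}), (\ref{row}) hold. On $I$ we have $\alpha\cdot(\mu*\alpha)=1-\alpha$. Also $\int\varphi\le(\ell\int_I\alpha)^{1/2}+1$. Thus (\ref{mass}) will follow from $\int_I\alpha=o(\ell)$.

The total mass $|\mu|$ is at most $U^{O(1)}$, and $\alpha\cdot(\mu*\alpha)\le\min(1,|\mu|/\tau)$. Therefore $S=O(\ell)$. Assume that $\int_I\alpha\ge\delta\ell$ along a subsequence, where $\delta>0$. The functions
\[
C_T(\lambda)=\frac1\ell\int\alpha(x)\alpha(x-\lambda)\,dx
\]
are nonnegative, positive definite and uniformly bounded, and they satisfy (\ref{lip}). Along a further subsequence they converge locally uniformly to a function $C$ with the same properties. For fixed $R>0$, the function $\alpha_R(x)=R^{-1}\int_0^R\alpha(x-\lambda)d\lambda$ has integral at least $\delta\ell$ over $[0,\ell+R]$. By Cauchy's inequality,
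\[
\frac1{R^2}\int_0^R\!\!\int_0^RC(\lambda-\lambda')\,d\lambda\,d\lambda'=\lim\frac1\ell\int\alpha_R^2\,dx\ge\delta^2.
\]
By Bochner's theorem $C(\lambda)=\int e^{i\lambda\xi}d\beta(\xi)$ for a finite positive measure $\beta$. Letting $R\to\infty$, we find $\beta(\{0\})\ge\delta^2$. By dominated convergence, the mean of $C$ over an interval of length $R$ tends to $\beta(\{0\})$ uniformly in the position of the interval. So for some $R$, every such interval contains a point where $C\ge\delta^2/2$. Now (\ref{lip}) gives $C\ge\delta^2e^{-2MR}/2$ everywhere. But for every fixed $Y$,
\[
\sum_{1<n\le Y}|c_n|^2C(\log n)\le\limsup S/\ell<\infty,
\]
and the bound does not depend on $Y$. This contradicts (\ref{div}). $\square$

\begin{proposition}
\label{traces}For the weight of Lemma \ref{bal}, the selfadjoint operator $K=[w\psi_X]$ satisfies
\[
\tr K^2=(1+o(1))\frac{US}{2\pi},\qquad\tr K^4\le(3+o(1))\frac{US}{2\pi}.
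\]
\end{proposition}

\textit{Proof.} In this proof all sums over $r$ are restricted by $H(r)\le X$. For $j=2,4$ we have
\begin{equation}
\tr K^j=\sum_{r_1,\dots,r_j}c_{r_1}\cdots c_{r_j}\int_{\mathbb R^j}\prod_{i=1}^j\alpha(x_i)W(u_i)\,dx_1\cdots dx_j,\label{tr}
\end{equation}
where $u_i=x_i-x_{i+1}-\log r_i$ and $x_{j+1}=x_1$. Note that $\sum u_i=-\log(r_1\cdots r_j)$. The variable $x_1$ and any $j-1$ of the $u_i$ can serve as variables of integration.

Suppose that $r_1\cdots r_j\ne1$. This product is a ratio $n/n'$ of different positive integers with $nn'\le X^4$, so
\[
|\log(n/n')|\ge\frac1{2\min(n,n')}\ge\frac1{2X^2}.
\]
At each point of the domain some $|u_i|$ is then at least $1/(8X^2)$, and (\ref{W}) gives $|W(u_i)|\le U\exp(-U^{2\varepsilon}/256)$. The other factors are integrated by means of (\ref{Wint}) and $\int\alpha\le\ell+1$. Since $\sum|c_r|=O(U)$, all these terms together contribute $o(1)$.

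Suppose now that $r_1\cdots r_j=1$. Put $x=x_1$,
\[
y_i=x-\log(r_1\cdots r_{i-1}),\qquad\Delta=|u_1|+\dots+|u_{j-1}|.
\]
Then $|x_i-y_i|\le\Delta$, and by (\ref{lip}),
\[
\prod\alpha(x_i)=\big(1+O(\Delta e^{8M\Delta})\big)\prod\alpha(y_i).
\]
Integrate over $u_1,\dots,u_{j-1}$. The main term gives the value at $0$ of the $j$-fold convolution of $W$, which is $\frac1{2\pi}\int w^jdt\sim U/2\pi$. The error term gives $O(UV^{-1}\log^2U)=o(U)$, by $|W(u_j)|\le U$ and (\ref{Wint}). Hence the integral in (\ref{tr}) equals
\[
(1+o(1))\frac U{2\pi}\int\prod\alpha(y_i)\,dx,
\]
uniformly in $r_1,\dots,r_j$. For $j=2$ we have $c_{r_1}c_{r_2}=|c_{r_1}|^2$, and the first assertion follows.

For $j=4$ we introduce the functions
\[
e_r(x)=|c_r|\varphi(x)\varphi(x-\log r).
\]
By (\ref{row}), $\sum_re_r(x)^2\le1$. It remains to show that
\begin{equation}
\sum_{r_1r_2r_3r_4=1}\int\prod_{i=1}^4e_{r_i}(y_i)\,dx\le3S+o(\ell).\label{four}
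\end{equation}
A prime that occurs in one of the $r_i$ must occur in another. So either at least three of the $r_i$ are nontrivial powers of the same prime, or the quadruple has one of the forms
\[
(r,r^{-1},q,q^{-1}),\qquad(r,q,q^{-1},r^{-1}),\qquad(r,q,r^{-1},q^{-1}),
\]
where $q$ runs over the same set as $r$, the value $1$ included. Since $\mu$ is even, each of the first two forms contributes
\[
\int\alpha^2\cdot(\mu*\alpha)^2dx\le S.
\]
In the third form both $y_2$ and $y_4$ differ from each of $y_1,y_3$ by one of the steps $\pm\log r$, $\pm\log q$. The inequality $2\alpha(y_1)\alpha(y_3)\le\alpha(y_1)^2+\alpha(y_3)^2$ thus bounds its contribution by the same integral.

In the remaining quadruples, three powers of one prime determine the fourth entry. We bound the factor of that entry by $1$ and apply H\"older's inequality, first to the integral and then to the sum over exponents. The contribution is at most
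\[
4\sum_p\Big(\sum_{k\ne0}\|e_{p^k}\|_{L^3}\Big)^3\le4\Big(\sum_{k\ne0}k^{-2}\Big)^2\int\sum_p\sum_{k\ne0}k^4e_{p^k}(x)^3\,dx.
\]
By (\ref{ck}) we have $k^4e_{p^k}(x)\ll\varphi(x)$. As $\sum e_r^2\le1$, the right side is $\ll\int\varphi\,dx=o(\ell)$. This proves (\ref{four}). $\square$

Take $B=1$ in Lemma \ref{rank}. From (\ref{schmidt}) and Cauchy's inequality we obtain
\[
\tr K^2\le\big(N(T,U)\tr K^4\big)^{1/2}+o(U\ell).
\]
Proposition \ref{traces} and (\ref{mass}) now show that under assumption (\ref{div}),
\begin{equation}
N(T,U)\ge(1-o(1))\frac{US}{6\pi}\ge\Big(\frac{1-4\varepsilon}{12\pi}-o(1)\Big)U\log U.\label{res}
\end{equation}

\section{The almost periodic case and completion of the proofs}

If the series (\ref{div}) converges, the function $\psi_X$ can be approximately inverted, and the bound improves.

\begin{proposition}
\label{AP}Let $A>0$ be arbitrary and $X=U^{A+\varepsilon}$. Suppose that $\sum_{n>1}|c_n|^2<\infty$ and
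\begin{equation}
\lim_{Y\to\infty}\limsup_{T\to\infty}\frac1U\int_T^{T+U}\Big|\sum_{Y<n\le X}c_nn^{-it}\Big|^2dt=0.\label{tail}
\end{equation}
Then $N(T,U)\ge(\frac A{2\pi}-o(1))U\log U$.
\end{proposition}

\textit{Proof.} Let $\delta>0$. We first find $B$ as in Lemma \ref{rank} such that
\begin{equation}
\limsup_{T\to\infty}\frac1U\int_T^{T+U}|B\psi_X-1|^2dt\le\delta.\label{inv}
\end{equation}
If $d\ne0$, then $|c_1|\to\infty$, while the mean square of $\psi_X-c_1$ is bounded by (\ref{tail}). In this case we take $B=1/c_1$.

If $d=0$, then $c_1\to g_0$. Let $\chi_p$ be independent random variables, uniformly distributed on the unit circle. The sums
\[
\Psi_Y=g_0+2\Re\sum_{1<p^k\le Y}c_{p^k}\chi_p^k
\]
converge in $L^2$ to a random variable $\Psi$. Choose a prime $p$ for which some $c_{p^k}\ne0$. The terms with this prime form a nonconstant real analytic function of $\chi_p$, since by (i) their coefficients decrease geometrically. This function takes each value finitely many times and is independent of the other terms. Consequently $\Psi\ne0$ almost surely.

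Let $P$ be the Haar measure on the infinite torus. Trigonometric polynomials are dense in $L^2(\Psi^2dP)$, and this space contains $1/\Psi$. So there is a trigonometric polynomial $\tilde B$ in finitely many $\chi_p$ with $\int|\tilde B\Psi-1|^2dP<\delta$. Define $B(t)$ by the substitution $\chi_p=p^{-it}$. For fixed $Y$, unique factorization gives
\[
\frac1U\int_T^{T+U}|B\psi_Y-1|^2dt\to\int|\tilde B\Psi_Y-1|^2dP.
\]
The function $B$ is bounded and does not depend on $Y$. Letting $Y\to\infty$ and using (\ref{tail}), we get (\ref{inv}).

Take the indicator function of $I$ as the weight. Since $|\psi_X|\le U^{O(1)}$, estimates (\ref{wdec}), (\ref{HS}) and (\ref{inv}) imply
\[
\|[w]-[wB\psi_X]\|^2\le(\delta+o(1))\frac{U\ell}{2\pi}.
\]
By Lemma \ref{rank} the same bound holds for $\|[w]-K_0\|^2$. The singular numbers of $[w]$ are at most $1$, and by (\ref{W}) and (\ref{Wint}),
\[
\|[w]\|^2=\int\max(\ell-|u|,0)\,|W(u)|^2du=\frac\ell{2\pi}\int w^2dt+O(U/V)\sim\frac{U\ell}{2\pi}.
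\]
Inequality (\ref{schmidt}) for $K=[w]$ gives $N(T,U)\ge(1-\delta-o(1))U\ell/2\pi$, where $\delta$ is arbitrary. $\square$

To check (\ref{tail}), we use the mean value theorem of Montgomery and Vaughan \cite{MV}: for any finite sequence $f_n$, with an absolute implied constant,
\begin{equation}
\frac1U\int_T^{T+U}\Big|\sum f_nn^{-it}\Big|^2dt\ll\sum|f_n|^2\Big(1+\frac nU\Big).\label{mv}
\end{equation}

\textit{Proof of Theorem} \ref{main}. If (\ref{div}) holds, the assertion follows from (\ref{res}), since $\varepsilon$ is arbitrary. Otherwise take $A=1-\varepsilon$, so that $X=U$. Then (\ref{mv}) implies (\ref{tail}), and Proposition \ref{AP} gives the assertion with the larger constant $1/(2\pi)$. $\square$

\textit{Proof of Corollary} \ref{cor}. Since $F\ne G$, the function $b=b_G-b_F$ does not vanish identically. Apply Theorem \ref{main} to $m=m_G-m_F$ on the intervals $(2^{-j}T,2^{1-j}T]$, $1\le j\le j_0$, and add the results. As $j_0$ is arbitrary, this gives the first assertion. If $d_F\le d_G$, then $\sum_{0<\Im\rho\le T}m(\rho)\ge-O(T)$ by (\ref{rvm}). The second assertion follows, because $m$ has integer values and $2\max(m,0)=|m|+m$. $\square$

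\textit{Proof of Theorem} \ref{smo}. Assume that $F\ne G$, and put $b=b_F-b_G$ and $U=T/\log T$. Choose $A>d_F+d_G$ and $\varepsilon$ so that $(A+\varepsilon)\eta<1$. We split the sequence $c_n$ into three parts and verify the hypotheses of Proposition \ref{AP} for each of them.

We have $b(p)=u_p+v_p$. For fixed $k$, the number $b_F(p^k)$ is a universal polynomial in $a_F(p),\dots,a_F(p^k)$. Hence $b(p^k)\ll_{k,\delta}p^\delta$ for every $\delta>0$. We use this bound when $k(1/2-\theta)\le2$ and condition (i) for larger $k$, and find that $\sum_p\sum_{k\ge3}|c_{p^k}|<\infty$. These terms, together with those arising from $u_p$, form an absolutely summable sequence, for which both hypotheses are clear.

The terms arising from $v_p$ are square summable, since $\eta<1$. By (\ref{mv}), their mean square in (\ref{tail}) is
\[
\ll Y^{\eta-1}\log^2Y+U^{-1}X^\eta\log^2X,
\]
and the second summand tends to zero as $T\to\infty$.

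For squares of primes we have $|c_{p^2}|^2\ll p^{-2+\delta}$, where we choose $0<\delta<\min(\eta,1/2)$. These terms are square summable too. Apply (\ref{mv}) to $\sum c_{p^2}p^{-2it}$, with $2t$ as the variable. Its mean square is
\[
\ll\sum_{Y<p^2\le X}p^{-2+\delta}\Big(1+\frac pU\Big)\ll Y^{-1/4}+U^{-1}X^{\delta},
\]
and again the second summand tends to zero.

Proposition \ref{AP} now gives $N(T,U)\ge(A-o(1))U\log T/2\pi$. On the other hand, (\ref{rvm}) gives $N(T,U)\le(d_F+d_G+o(1))U\log T/2\pi$. This contradicts the choice of $A$. $\square$

\end{document}
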